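\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\mathrm{top}}
\newenvironment{proof}{{\bf Proof:\ }}{\hfill$\Box$\medskip}

\begin{document}
\title{Fast and precise distance queries in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We show that every set of $n$ points in Euclidean space, of any dimension, has a
$(1+\eps)$-approximate distance oracle that occupies $O(\eps^{-2}n)$ words and
answers queries in worst-case time $O(\eps^{-2})$. The same holds in $\ell_1$.
This size is optimal. It was previously attained only with a query time that
grows with both $n$ and the aspect ratio.

Our method also gives two general theorems. Every metric with constant-size
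distance sketches of approximation $D$ has an oracle with stretch $O(D)$, size
$O(n)$ and constant query time. Every metric with padding parameter $\beta$ has
an oracle with stretch $O(t)$, size $O(e^{\beta/t}n)$ and a query time that is an
absolute constant. Thus the factor $n^{1/t}$ in the oracle of Mendel and Naor can
be replaced by $2^{\lambda/t}$ for doubling dimension $\lambda$, and by $r^{1/t}$
for $K_r$-minor-free graphs. Both tradeoffs are tight up to the word size and the
constant in the stretch.
\end{abstract}

\section{Introduction}

Let $(X,d)$ be a metric space on $n$ points. A distance oracle with stretch
$\alpha$ is a data structure that receives the names of two points $x,y$ and,
with no further access to the metric, returns a value between $d(x,y)$ and
$\alpha\,d(x,y)$. Ideally it has linear size, constant query time, and stretch
close to $1$.

General metrics do not allow all three at once. Thorup and Zwick \cite{TZ05}
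obtained stretch $2t-1$ with size $O(tn^{1+1/t})$ and query time $O(t)$, and
showed that the exponent must be $1+\Omega(1/t)$. Mendel and Naor \cite{MN07}
obtained stretch $O(t)$ with size $O(n^{1+1/t})$ and constant query time, and
Chechik \cite{Che15} brought their stretch down to $2t-1$.

Much more is possible when the doubling dimension $\lambda$ is small. Improving
on Har-Peled and Mendel \cite{HM06}, Bartal, Gottlieb, Kopelowitz, Lewenstein and
Roditty \cite{BGKLR} gave a $(1+\eps)$-approximate oracle whose query time is
independent of $n$, $\eps$ and $\lambda$. Its size, however, is
$[\eps^{-O(\lambda)}+2^{O(\lambda\log\lambda)}]n$. This is no better than the
distance matrix when $\lambda$ is of order $\log n$, as it is for typical
high-dimensional point sets.

Here we show that constant query time does not require low dimension. It is
enough that the metric allow a cheap randomized test of whether two points are
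close, at each single scale. We turn such tests into an oracle for all scales and
all pairs, with no dependence on $n$ in the query time or in the space per point.

\paragraph{Related work.}
For Euclidean point sets, dimension reduction \cite{JL84} gives size
$O(\eps^{-2}n\log n)$ words and query time $O(\eps^{-2}\log n)$. Indyk and Wagner
\cite{IW22} proved that for distances in $[1,\Phi]$ the optimal size is
$\Theta(\eps^{-2}n\log n+n\log\log\Phi)$ \emph{bits} (for $\eps\ge n^{-0.49}$,
say). Their structure answers a query in time
$O(\eps^{-2}\log n\cdot\log(\eps^{-1}\Phi\log n))$.

For larger stretch, oracles for restricted families are usually derived from
covers by trees or clusters. Bartal, Fandina and Neiman \cite{BFN19} cover a
doubling metric by $O(2^{\lambda/t}\lambda\log t)$ trees with stretch $O(t)$, and
a query inspects every tree. Elkin and Shabat \cite{ES26} recently gave stretch
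$O(t)$ for $K_r$-minor-free graphs with $O(r^{1/t}\log^{2+1/t}n)$ trees, and
derived path-reporting structures for these and other families. For minor-free
graphs, Chang et al.\ \cite{CCLMST} achieve stretch $1+\eps$, but both the query
time and the space per vertex depend on $r$ and $\eps$.

\paragraph{Our contribution.}
We prove three theorems, which Table~\ref{tab} compares with earlier bounds.
\begin{itemize}
\item A metric that has constant-size sketches with approximation $D$ has an
oracle with stretch $O(D)$, size $O(n)$ and query time $O(1)$
(Theorem~\ref{thm:sketch}).
\item Subsets of $\ell_p$, $1\le p\le2$, have $(1+\eps)$-approximate oracles with
size $O(\eps^{-2}n)$ and query time $O(\eps^{-2})$ (Theorem~\ref{thm:euclid}).
For fixed $\eps$, size and query time are simultaneously optimal.
\item A metric with padding parameter $\beta$ has an oracle with stretch $O(t)$,
size $O(e^{\beta/t}n)$ and query time $O(1)$ (Theorem~\ref{thm:padded}). The case
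$\beta=O(\log n)$ is the tradeoff of \cite{MN07}.
\end{itemize}
Randomness is used only in preprocessing, and the finished structures are correct
on every pair. They are static, and we do not optimize their construction time.

\begin{table}[t]
\small\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{||c|c|c|c|c||}
\hline
Metric & Reference & Stretch & Size (words) & Query time\\
\hline\hline
$\ell_2$ & \cite{JL84} & $1+\eps$ & $O(\eps^{-2}n\log n)$ & $O(\eps^{-2}\log n)$\\
$\ell_1,\ell_2$ & \cite{IW22} & $1+\eps$ & $O(\eps^{-2}n)$ &
 $O(\eps^{-2}\log n\log(\eps^{-1}\Phi\log n))$\\
$\ell_1,\ell_2$ & Theorem~\ref{thm:euclid} & $1+\eps$ & $O(\eps^{-2}n)$ & $O(\eps^{-2})$\\
\hline
$D$-sketchable & Theorem~\ref{thm:sketch} & $O(D)$ & $O(n)$ & $O(1)$\\
\hline
general & \cite{MN07} & $O(t)$ & $O(n^{1+1/t})$ & $O(1)$\\
\hline
doubling & \cite{BFN19} & $O(t)$ & $O(2^{\lambda/t}\lambda\log t\cdot n)$ &
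 $O(2^{\lambda/t}\lambda\log t)$\\
doubling & Corollary~\ref{cor} & $O(t)$ & $O(2^{\lambda/t}n)$ & $O(1)$\\
\hline
$K_r$-minor-free & \cite{ES26} & $O(t)$ & $r^{1/t}n\log^{O(1)}n$ & grows with $n$\\
$K_r$-minor-free & Corollary~\ref{cor} & $O(t)$ & $O(r^{1/t}n)$ & $O(1)$\\
\hline
\end{tabular}
\caption{Earlier and new oracles.}\label{tab}
\end{table}

As in \cite{BGKLR}, the difficulty is to find the scale of $d(x,y)$ without a
binary search. There this is done with a snowflake embedding and a table of
nearby pairs, and both rely on low dimension. We index scales by population
instead. Around each point we consider the radii at which a ball holds about
$M_1,M_2,\ldots$ points, where $M_{k+1}=M_k^{3/2}$. Once we know between which
two radii $d(x,y)$ lies, we can move to a sample of density $1/M_k$, whose points
can afford large tables.

The main step is to compare $d(x,y)$ with all these radii at once. With sketches,
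the $k$-th comparison matters for only about $M_{k+1}$ points $y$. It therefore
needs only $O(\log M_{k+1})$ bits, and all comparisons together fit in $O(1)$
words. With padded decompositions, we let the $k$-th comparison be imprecise by a
factor $2^{O(k^2)}$. The losses in probability are then summable, and the sample
is sparse enough to pay for repairing the error.

Several ingredients are borrowed. Samples, pivots and bunches come from
\cite{TZ05}, and doubly exponential sampling rates from \cite{TZ06}. Repeatedly
removing the well-served points is the device of \cite{MN07}. Guarantees that
depend on the population of a ball, or on a priority, appear in local embeddings
\cite{ABN07} and prioritized labelings \cite{FGK20}. Describing a point by its
displacement from a nearby point is central to \cite{IW22}.

\paragraph{Paper outline.}
Section~\ref{sec:prelim} collects standard tools, and Section~\ref{sec:backbone}
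builds the structure shared by all our oracles. Section~\ref{sec:main} proves the
three theorems and derives their consequences. Four technical lemmas are proved
in Section~\ref{sec:tech}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $B(x,\rho)$ is the closed ball. We assume that
$n$ exceeds a suitable constant and that the query points are distinct. The
letter $n$ always denotes $|X|$, even when we work with a subset of $X$.

\paragraph{Model.}
We use the word RAM with words of $\Omega(\log n)$ bits, and measure size in
words. As usual, a floating-point distance with an $O(\log n)$-bit mantissa fits
in $O(1)$ words. A function of $\frac12\log n$ bits can be tabulated in
$O(\sqrt n)$ words, and such tables are stored once. In particular, we can count
and locate the ones in an $O(\log n)$-bit string in constant time.

\paragraph{Trees and dictionaries.}
Lowest common ancestor (LCA) queries, level ancestor queries and static
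dictionary lookups take $O(1)$ worst-case time with linear space
\cite{BF00,BF04,FKS84}.

\paragraph{Separation query.}
Let $P_0,\ldots,P_m$ be partitions of a set $Y$, with $P_0$ the partition into
singletons, and write $P_j(x)$ for the cluster of $x$. A separation query on
$x\ne y$ asks for the largest $j$ with $P_j(x)\ne P_j(y)$. It is an LCA query in
the compressed trie of the strings $P_m(x)\cdots P_0(x)$. Only the shape of the
trie and the string depths of its nodes are needed, so the size is $O(|Y|)$
regardless of $m$.

\paragraph{Sketches.}
Fix a constant $s$ and a decoder
$g:\{0,1\}^s\times\{0,1\}^s\to\{\mbox{near},\mbox{far}\}$. For $D\ge1$, a metric
is \emph{$D$-sketchable} if for every threshold $\Delta>0$ there is a random map
$\sigma:X\to\{0,1\}^s$ such that, for all $x,y$, the value
$g(\sigma(x),\sigma(y))$ is
\begin{itemize}
\item ``near'' with probability at least $2/3$ if $d(x,y)\le\Delta$, and
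\item ``far'' with probability at least $2/3$ if $d(x,y)>D\Delta$.
\end{itemize}
This is the usual notion \cite{AKR15}. A decoder that depends on $\Delta$ or on
the random bits can be made fixed by appending the row $g(\sigma(x),\cdot)$ to
$\sigma(x)$.

\paragraph{Padded decompositions.}
For $\beta>0$ and $0<\delta\le1$, a metric is
\emph{$(\beta,\delta)$-decomposable} if for every $\Delta>0$ it has a random
partition $P$ into clusters of diameter at most $\Delta$ with
\[
\Pr[B(x,\gamma\Delta)\subseteq P(x)]\ge e^{-\beta\gamma}
\qquad(x\in X,\ 0\le\gamma\le\delta).
\]
A metric has doubling dimension at most $\lambda$ if each ball is covered by
$2^\lambda$ balls of half its radius. Such metrics are
$(O(\lambda),\Omega(1))$-decomposable \cite{GKL03,Fil19}. Shortest-path metrics
of weighted $K_r$-minor-free graphs are $(O(\log r),\Omega(1))$-decomposable
\cite[Theorem~1]{CF25}. Sketchability and decomposability are preserved by
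scaling and by passing to subsets.

\section{Construction backbone}\label{sec:backbone}

Call a set of at most $n$ points \emph{normalized} if its nonzero distances lie
in $(1,n^7]$. The following standard reduction is proved in
Section~\ref{sec:aspect}.

\begin{lemma}\label{lem:aspect}
There are subsets of $X$, of total cardinality at most $4n$ and each normalized
after scaling, with the following property. A structure of size $O(n)$ maps any
$x\ne y$ in $O(1)$ time to one of these subsets and two distinct points $x',y'$
in it, such that $d(x,x'),d(y,y')\le d(x,y)/n^2$.
\end{lemma}

Answering for $x',y'$ in place of $x,y$ costs a factor $1+O(n^{-2})$ in the
stretch. It thus suffices to build oracles for a normalized set $S$, with size
proportional to $|S|$. We fix such a set and let $L=\lfloor7\log n\rfloor+1$.

\paragraph{Hierarchy.}
We use nested nets, as in \cite{HM06,BGKLR}. Let $N_0=S$, and for $i\ge1$ let
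$N_i$ be a maximal subset of $N_{i-1}$ whose pairwise distances exceed $2^i$.
Then $N_L$ is a single point, the root. Let $\tp(u)$ be the largest $i\le L$ with
$u\in N_i$. A point $u$ with $\tp(u)=i<L$ is given a parent in $N_{i+1}$ within
distance $2^{i+1}$.

Let $x_i$ be the first point of $N_i$ on the path from $x$ to the root, and put
$x_i=x$ for $i<0$. Then
\begin{equation}\label{eq:net}
d(x_i,x_{i+1})\le2^{i+1}\qquad\mbox{and}\qquad d(x,x_i)<2^{i+1}.
\end{equation}
The values of $\tp$ increase strictly along the path, and $x$ records them in a
mask of $L+1$ bits. Counting the ones below position $i$ and making a level
ancestor query finds $x_i$ in $O(1)$ time.

For $0\le i\le L$ and $u\in N_i$, call the pair $(u,i)$ \emph{$c$-active} if
another point of $N_i$ lies within distance $c2^i$ of $u$. Active pairs are few,
whatever the dimension.

\begin{lemma}\label{lem:active}
For $c\ge2$ there are $O(|S|\log c)$ $c$-active pairs.
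\end{lemma}
\begin{proof}
Let $m=\lceil\log c\rceil+1$. Points of $N_{i+m}$ are more than $2c2^i$ apart. So
if $u\in N_{i+m}$ and $(u,i)$ is active, the witness lies in
$N_i\setminus N_{i+m}$, and different such $u$ have different witnesses. Level
$i$ therefore has at most $2|N_i\setminus N_{i+m}|$ active pairs. Each point lies
in $N_i\setminus N_{i+m}$ for at most $m$ values of $i$.
\end{proof}

\paragraph{Samples.}
Given a parameter $\mu\ge2$, set $M_0=1$ and $M_k=\mu^{(3/2)^{k-1}}$ for $k\ge1$.
Let $J=O(\log\log n)$ be the largest index with $M_J\le n$. Put $A_0=S$. For
$1\le k\le J$, form $A_k$ by keeping each point of $A_{k-1}$ independently with
probability $M_{k-1}/M_k$. Put $A_{J+1}=\emptyset$.

Define $r_k(x)=d(x,A_k)$, which is $\infty$ if $A_k$ is empty. For nonempty $A_k$
we have $|r_k(x)-r_k(y)|\le d(x,y)$. Let $R_k(x)$ be $r_k(x)$ rounded down to a
power of two, with $0$ and $\infty$ unchanged. A finite nonzero $R_k(x)$ equals
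$2^i$ for some $0\le i<L$. Hence $R_0(x),\ldots,R_{J+1}(x)$ occupy
$O((\log\log n)^2)$ bits in all, and we store them with $x$.

The \emph{bunch table} is a dictionary of all ordered pairs $p\ne q$ such that,
for some $k\le J$, we have $p,q\in A_k$ and $d(p,q)<r_{k+1}(p)$. It stores
$\lceil d(p,q)\rceil\le2d(p,q)$ with each pair.

\paragraph{Structural lemmas.}
We first bound the populations of the balls and the size of the table.

\begin{lemma}\label{lem:sample}
(i) For $x\in S$ and $k\le J+1$, the expected number of $y\in S$ with
$d(x,y)<r_k(x)$ is at most $M_k$. (ii) The bunch table has expected size
$O(\mu|S|)$.
\end{lemma}
\begin{proof}
(i) Sort $S$ by distance from $x$. For $k\le J$, the points being counted precede
the first point of $A_k$, and each point is in $A_k$ independently with
probability $1/M_k$. For $k=J+1$, use $|S|\le n<M_{J+1}$.

(ii) Let $k<J$ and condition on $A_k$. By the same argument, each $p\in A_k$ has
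at most $M_{k+1}/M_k$ partners in expectation. So index $k$ contributes at most
$|S|M_{k+1}/M_k^2$. Index $J$ contributes at most
$|S|^2/M_J^2\le|S|M_{J+1}/M_J^2$. The sum is at most
$|S|(\mu+\sum_{k\ge1}M_k^{-1/2})$.
\end{proof}

We cannot afford a pointer from every point to every sample. The next lemma,
proved in Section~\ref{sec:pivot}, provides a substitute.

\begin{lemma}\label{lem:pivot}
A structure of size $O(|S|)$ returns in $O(1)$ time, for any $x\in S$ and any $k$
with $A_k\ne\emptyset$, a \emph{pivot} $p\in A_k$ with $d(x,p)\le12R_k(x)$.
\end{lemma}

Our oracles use the samples through the following dichotomy.

\begin{lemma}\label{lem:rank}
Suppose that $r_k(x)\le\kappa\,d(x,y)$, where $\kappa\ge1$. Let $p,q\in A_k$ be
the pivots of $x,y$, and let $e=12(R_k(x)+R_k(y))$. Then
\[
d(x,p)+d(y,q)\le e\le36\kappa\,d(x,y).
\]
Moreover, given $x,y,k$, in $O(1)$ time we either
\begin{itemize}
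\item[(a)] obtain an estimate of $d(x,y)$ with stretch $O(\kappa)$, or
\item[(b)] learn that $r_{k+1}(x)\le73\kappa\,d(x,y)$.
\end{itemize}
\end{lemma}
\begin{proof}
The bounds on $e$ follow from Lemma~\ref{lem:pivot} and
$r_k(y)\le r_k(x)+d(x,y)$. They give $|d(p,q)-d(x,y)|\le e$. If $p=q$ or $(p,q)$
is in the bunch table, return $\lceil d(p,q)\rceil+e$, which lies between
$d(x,y)$ and $2d(x,y)+3e$. Otherwise $r_{k+1}(p)\le d(p,q)$, and so
$r_{k+1}(x)\le d(x,p)+d(p,q)\le d(x,y)+2e$.
\end{proof}

\section{Oracle queries in $O(1)$ time}\label{sec:main}

It remains to find a suitable index $k$ for Lemma~\ref{lem:rank}, and to deal
with outcome (b). We do so first from sketches, then refine the answer in the
Euclidean case, and finally turn to padded decompositions.

\subsection{Sketchable metrics}\label{sec:sketch}

\begin{theorem}\label{thm:sketch}
Every $D$-sketchable metric on $n$ points has a distance oracle with stretch
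$O(D)$, size $O(n)$ and worst-case query time $O(1)$. The hidden constants depend
only on the sketch size $s$.
\end{theorem}

Build the backbone with $\mu=2$, so that $(3/2)^J=\Theta(\log n)$. For
$1\le k\le J$ let $b_k=\lceil36\ln M_{k+1}\rceil=\Theta((3/2)^k)$. For each such
$k$ and each power of two $R$, draw a family $\Sigma_{k,R}$ of $b_k$ independent
sketches with threshold $R/(2D)$. These are independent of the samples.

The \emph{label} of $x$ contains all the values $R_k(x)$. For each $k$ with
$0<R_k(x)<\infty$, it also contains the images of $x$ under $\Sigma_{k,R}$ for
$R\in\{R_k(x)/2,R_k(x),2R_k(x)\}$. Since $\sum_kb_k=O(\log n)$, a label occupies
$O(1)$ words.

\paragraph{Step 1.}
For a query $(x,y)$ and $0\le k\le J+1$, we define \emph{test $k$} by the first
rule that applies.
\begin{enumerate}
\item If $R_k(x)=\infty$, it says ``near''.
\item If $R_k(x)=0$ or $R_k(y)\notin\{R_k(x)/2,R_k(x),2R_k(x)\}$, it says ``far''.
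\item Otherwise both labels contain images under $\Sigma_{k,R_k(x)}$, and the
test gives the majority of the $b_k$ decoded answers.
\end{enumerate}
Test $0$ always says ``far'' and test $J+1$ always says ``near''. The first step
computes the largest $k$ for which test $k$ says ``far''.

This takes $O(1)$ time. As $b_k$ grows geometrically, there is $k_0=J-O(1)$ such
that the radii and the sketches of index at most $k_0$ occupy at most
$\frac14\log n$ bits of a label. One table lookup therefore evaluates all tests
up to $k_0$. Each of the $O(1)$ other tests is a majority of $O(\log n)$ decoded
answers, which we count with $O(1)$ lookups. The tables depend only on $n$ and
the decoder.

\paragraph{Step 2.}
Call test $j$ \emph{wrong} if it says ``near'' although $d(x,y)\ge r_j(x)$, or
says ``far'' although $r_j(x)>4D\,d(x,y)$.

Rule 1 is never wrong, and neither is rule 2. Indeed, under rule 2 either
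$r_j(x)=0$, or one of $r_j(x),r_j(y)$ is at least twice the other. In both cases
$r_j(x)\le2d(x,y)$. Under rule 3 the threshold $\Delta=R_j(x)/(2D)$ satisfies
$r_j(x)/(4D)\le\Delta$ and $D\Delta<r_j(x)$. By Hoeffding's inequality, for any
fixed samples, test $j$ is wrong on a given pair with probability at most
$e^{-b_j/18}\le M_{j+1}^{-2}$.

Let $k$ be the result of Step 1. Call $(x,y)$ \emph{exceptional} if some test of
index at least $k$ is wrong. For such a pair, let $j$ be the largest index of a
wrong test, so that $k\le j\le J$. Test $j+1$ says ``near'' and is not wrong,
whence $d(x,y)<r_{j+1}(x)$. By Lemma~\ref{lem:sample}(i), the expected number of
exceptional pairs is at most
\[
\sum_{x\in S}\sum_{j=1}^{J}M_{j+1}\cdot M_{j+1}^{-2}=O(|S|).
\]
We store these pairs with their rounded-up distances in a dictionary. The second
step looks up $(x,y)$, and stops if the pair is found.

\paragraph{Step 3.}
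The pair is now not exceptional, so
\[
r_k(x)\le4D\,d(x,y)\qquad\mbox{and}\qquad d(x,y)<r_{k+1}(x).
\]
Apply Lemma~\ref{lem:rank} with $\kappa=4D$. In outcome (a) we are done. In
outcome (b), return $2R_{k+1}(x)$. This lies between $r_{k+1}(x)>d(x,y)$ and
$2r_{k+1}(x)=O(D)\,d(x,y)$.

The structure is correct for every outcome of the random choices, and its
expected size is $O(|S|)$. Fixing an outcome of at most the expected size proves
Theorem~\ref{thm:sketch}.\hfill$\Box$

\subsection{Euclidean metrics}\label{sec:euclid}

\begin{theorem}\label{thm:euclid}
Let $1\le p\le2$ and $1/n\le\eps\le1/2$. Every set of $n$ points in $\ell_p$, of
any dimension, has a distance oracle with stretch $1+\eps$, size $O(\eps^{-2}n)$
and worst-case query time $O(\eps^{-2})$.
\end{theorem}

We use two results of Schoenberg \cite{Sch38}. First, for $1\le p\le2$ the square
root of the $\ell_p$ metric embeds isometrically in Hilbert space. Since we can
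square the answer, it suffices to treat $p=2$. Second, for a Euclidean set $S$
and any $\rho>0$ there is a map $\varphi$ from $S$ to unit vectors with
$\langle\varphi(u),\varphi(v)\rangle=\exp(-d(u,v)^2/\rho^2)$. This map satisfies
\begin{equation}\label{eq:kernel}
\|\varphi(u)-\varphi(v)\|\le\sqrt2\,d(u,v)/\rho .
\end{equation}
We also use the fact that a random hyperplane through the origin separates two
vectors at angle $\theta$ with probability $\theta/\pi$ \cite{Cha02}.

\paragraph{Step 1.}
Take $\rho=\Delta$. A random hyperplane separates $\varphi(u)$ from $\varphi(v)$
with probability at most $\arccos(e^{-1})/\pi$ if $d(u,v)\le\Delta$, and at least
$\arccos(e^{-4})/\pi$ if $d(u,v)>2\Delta$. A constant number of hyperplanes thus
shows that $S$ is $2$-sketchable. By Section~\ref{sec:sketch} we obtain in $O(1)$
time a value $\tilde d$ with $d(x,y)\le\tilde d\le C_0\,d(x,y)$, where $C_0\ge1$
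is an absolute constant.

Put $C=8C_0$ and $i=\max\{0,\lfloor\log(\tilde d/(4C_0))\rfloor\}$. Then
\[
2^i\le d(x,y)<C2^i .
\]
Also $x_i\ne y_i$. This is clear if $i=0$, and otherwise it follows from
$d(x,y)\ge2^{i+2}$ and (\ref{eq:net}). As $d(x_i,y_i)<(C+4)2^i$, both $(x_i,i)$
and $(y_i,i)$ are $(C+4)$-active.

Let $\varphi_i$ be the map $\varphi$ for $\rho=C2^i$, and let
$G=\langle\varphi_i(x),\varphi_i(y)\rangle$. Then
$d(x,y)=C2^i\sqrt{\ln(1/G)}$, and $G$ lies in the fixed interval
$[e^{-1},e^{-1/C^2}]$. So it suffices to estimate $G$ with additive error
$O(\eta)$, where $\eta$ is a small constant multiple of $\eps$.

\paragraph{Step 2.}
We cannot store $\varphi_i(x)$ for every $x$ and $i$, so we write it as a sum of
shared vectors. Let $m=\lceil\log(1/\eta)\rceil$, and define
\[
z_0(x)=\varphi_i(x_i),\qquad
z_a(x)=\varphi_i(x_{i-a})-\varphi_i(x_{i-a+1})\quad(1\le a\le m).
\]
By (\ref{eq:net}), (\ref{eq:kernel}) and $C\ge8$, we have $\|z_a(x)\|\le2^{-a}$.
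For the same reasons, the sum $\sum_az_a(x)=\varphi_i(x_{i-m})$ is a unit vector
within distance $\eta$ of $\varphi_i(x)$. Therefore
\begin{equation}\label{eq:sum}
\Big|\,G-\sum_{a,b=0}^m\langle z_a(x),z_b(y)\rangle\Big|\le2\eta .
\end{equation}

Call $a$ the \emph{order} of $z_a(x)$. Over all queries, only $O(|S|)$ vectors of
each order occur. A vector of order $0$ is determined by an active pair, so
Lemma~\ref{lem:active} applies. For $a\ge1$, the vector $z_a(x)$ is zero unless
$u=x_{i-a}$ has $\tp(u)=i-a$. In that case it equals
$\varphi_{\tp(u)+a}(u)-\varphi_{\tp(u)+a}(\mbox{parent of }u)$, which depends
only on $u$ and $a$. The second step locates the records of all the nonzero
$z_a(x)$ and $z_b(y)$, each in $O(1)$ time.

\paragraph{Step 3.}
We now describe these records. Place all the vectors in one finite-dimensional
space, and draw a sequence of independent random hyperplanes. Let
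$T_a=\lceil3\cdot2^{-a}\eta^{-2}\ln n\rceil$. The record of a nonzero vector of
order $a$ holds its norm and its signs with respect to the first $T_a$
hyperplanes.

Consider vectors $z,z'$ of orders $a,b$ at angle $\theta$, and let
$c=\max\{a,b\}$. Let $f$ be the fraction of their first $T_c$ signs that differ.
By Hoeffding's inequality,
\[
\Pr\big[\,|f-\theta/\pi|>\eta2^{c/2}\,\big]\le2\exp(-2T_c\eta^22^c)\le2n^{-6}.
\]
There are $O(n\log n)$ vectors, so we can fix hyperplanes for which this event
occurs for no pair. Then $\|z\|\|z'\|\cos(\pi f)$ differs from
$\langle z,z'\rangle$ by at most
\[
2^{-a-b}\cdot\pi\eta2^{c/2}\le\pi\eta\,2^{-(a+b)/2}.
\]
The third step adds up these estimates over all $a,b$. The errors sum to
$O(\eta)$, so by (\ref{eq:sum}) we obtain $G$ to within $O(\eta)$. It is enough
to compute each term to within $\eta/(m+1)^2$. The cosine and the final
conversion to $d(x,y)$ can therefore be read from tables of size $O(\eta^{-2})$,
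stored once.

We pack $\Theta(\log n)$ signs in a word. The size of the records is then
\[
\sum_{a=0}^mO(|S|)(1+2^{-a}\eta^{-2})=O(\eta^{-2}|S|),
\]
and the query time is
\[
\sum_{a,b=0}^mO(1+2^{-\max\{a,b\}}\eta^{-2})=O(m^2+\eta^{-2})=O(\eta^{-2}).
\]
Multiplying the result by $1+O(\eta)$ makes it an overestimate. This proves
Theorem~\ref{thm:euclid}.\hfill$\Box$

\medskip
Apart from the $O(n)$ scaling exponents of Lemma~\ref{lem:aspect}, every stored
word has $O(\log n)$ bits. For distances in $[1,\Phi]$ the oracle thus takes
$O(\eps^{-2}n\log n+n\log\log\Phi)$ bits, which matches the lower bound of
\cite{IW22}.

\subsection{Decomposable metrics}\label{sec:padded}

\begin{theorem}\label{thm:padded}
Let $X$ be a $(\beta,\delta)$-decomposable metric on $n$ points. For every
$t\ge1/\delta$, it has a distance oracle with stretch $O(t)$, size
$O(e^{\beta/t}n)$ and worst-case query time $O(1)$. All hidden constants are
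absolute.
\end{theorem}

Put $\tau=\max\{2,e^{\beta/t}\}$. It suffices to obtain stretch $O(t)$ with size
$\tau^{O(1)}n$, since we may then multiply $t$ by a large constant. Taking
$\Delta=th\rho$ and $\gamma=1/(th)$ in the definition gives the following.
\begin{itemize}
\item[(P)] For $\rho>0$ and $h\ge1$, every subset $Y$ has a random partition into
clusters of diameter at most $th\rho$, in which each ball $B(x,\rho)\cap Y$,
$x\in Y$, lies in one cluster with probability at least $\tau^{-1/h}$.
\end{itemize}

We need two lemmas, proved in Sections~\ref{sec:peel} and~\ref{sec:window}. The
first is the argument of \cite{MN07}. The second resolves a window of $m$ scales,
at a cost exponential in $m$.

\begin{lemma}\label{lem:peel}
Suppose that every nonempty $Y\subseteq Z$ has a set of at least $\alpha|Y|$ good
points, and a structure of size at most $w|Y|$ that handles in $O(1)$ time each
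pair $(x,y)\in Y\times Y$ with $x$ good. Then a structure of size
$O(w|Z|/\alpha)$ handles every pair of $Z$, in one of its two orders, in $O(1)$
time.
\end{lemma}

\begin{lemma}\label{lem:window}
Let $A$ be a normalized set satisfying (P), and let $m\ge1$ be an integer. There
is a structure of size $O(\tau^{2m+2}|A|)$ that, given $p,q\in A$ and an integer
$0\le i\le L$, does one of the following in $O(1)$ time. It either certifies that
$d(p,q)>2^{i+m}$, or returns a value $\tilde d$ with
$d(p,q)\le\tilde d=O(t(d(p,q)+2^i))$.
\end{lemma}

\paragraph{Construction.}
Let $h_k=4k^2$ and $m_k=2h_{k+1}$. Choose an absolute constant $c_1$ with
$c_1(3/2)^{k-1}\ge2m_k+2+k$ for all $k\ge1$, and build the backbone with
$\mu=\tau^{c_1}$. On each nonempty $A_k$, build the structure of
Lemma~\ref{lem:window} with $m=m_k$. The expected total size of these structures
is
\[
O\Big(\sum_{k\ge0}\tau^{2m_k+2}|S|/M_k\Big)
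=O\Big(\big(\tau^{18}+\sum_{k\ge1}\tau^{-k}\big)|S|\Big).
\]
Together with Lemma~\ref{lem:sample}(ii), this lets us fix samples for which
everything so far has size $\tau^{O(1)}|S|$.

Next we draw independent partitions $Q_0,\ldots,Q_{J+1}$ of $S$. The partition
$Q_0$ consists of singletons, and $Q_k=\{S\}$ whenever $A_k$ is empty. For the
other $k$, we form $Q_k$ as follows.
\begin{enumerate}
\item Each point of $A_k$ is a singleton cluster.
\item Cut the integers into blocks of $h_k$ consecutive values, with a uniformly
random offset. Group the points $x\notin A_k$ by the block that contains
$\log R_k(x)$.
\item Partition each group by (P) with $h=h_k$ and $\rho=2^\ell$, where $\ell$ is
the largest integer in its block.
\end{enumerate}
For $x\notin A_k$ we have $R_k(x)\le2^\ell\le2^{h_k}R_k(x)$, and hence
\begin{equation}\label{eq:diam}
\mathrm{diam}\,Q_k(x)\le t\,h_k2^{h_k}R_k(x)\le t\,2^{2h_k}R_k(x).
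\end{equation}

Call $x$ \emph{good} if, for every $k$, the cluster $Q_k(x)$ contains all $y$
with $d(x,y)<r_k(x)/2$. We claim that each $x$ is good with probability at least
$1/(6\tau)$.

The condition for $k$ is automatic when $r_k(x)$ is $0$ or $\infty$. Otherwise,
each such $y$ has $r_k(x)/2<r_k(y)<3r_k(x)/2$. So $y\notin A_k$, and
$\log R_k(y)$ is within $1$ of $\log R_k(x)$. With probability $1-2/h_k$, the
three possible values of $\log R_k(y)$ lie in one block. Given this, all these
$y$ are in the group of $x$ and within distance $R_k(x)\le\rho$ of $x$. By (P),
they then lie in $Q_k(x)$ with probability at least $\tau^{-1/h_k}$. Since
$\sum_{k\ge1}1/h_k=\pi^2/24<5/12$, we get
\[
\Pr[x\mbox{ is good}]\ge\prod_{k\ge1}\Big(1-\frac2{h_k}\Big)\tau^{-1/h_k}
\ge\frac1{6\tau}.
\]
Fix partitions for which at least $|S|/(6\tau)$ points are good, and store their
separation structure. We now answer a query $(x,y)$ with $x$ good.

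\paragraph{Step 1.}
A separation query finds the largest $k$ with $Q_k(x)\ne Q_k(y)$. Then $k\le J$,
and $r_k(x)\le2d(x,y)$ because $x$ is good.

\paragraph{Step 2.}
Apply Lemma~\ref{lem:rank} with $\kappa=2$. In outcome (a) we are done. In
outcome (b) we have pivots $p,q\in A_k$ and a value $e\le72d(x,y)$, so that
$d(p,q)\le73d(x,y)$. We also know that $r_{k+1}(x)\le146d(x,y)$, so $A_{k+1}$ is
nonempty. The distinct points $x,y$ share a cluster of $Q_{k+1}$, and therefore
$x\notin A_{k+1}$. Write $R_{k+1}(x)=2^i$. By (\ref{eq:diam}),
\[
2^i/146\le d(x,y)\le t\,2^{i+m_k}.
\]

\paragraph{Step 3.}
Query the window structure of $A_k$ with $p,q,i$. If it returns $\tilde d$, we
answer $\tilde d+e$. This is at least $d(x,y)$, and it is $O(t)\,d(x,y)$ because
$d(p,q)$, $2^i$ and $e$ are all $O(d(x,y))$. If instead it certifies that
$d(p,q)>2^{i+m_k}$, we answer $t\,2^{i+m_k}$, which lies between $d(x,y)$ and
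$73t\,d(x,y)$.

Subsets of a normalized set are normalized, so the whole construction applies to
each of them. Lemma~\ref{lem:peel} with $\alpha=1/(6\tau)$ now gives an oracle of
size $\tau^{O(1)}|S|$ for all pairs. This proves
Theorem~\ref{thm:padded}.\hfill$\Box$

\subsection{Consequences and variants}

The decompositions quoted in Section~\ref{sec:prelim} give the following, on
applying Theorem~\ref{thm:padded} with a large constant multiple of $t$.

\begin{corollary}\label{cor}
For every $t\ge1$ there are oracles with stretch $O(t)$, query time $O(1)$, and
size
\begin{itemize}
\item $O(2^{\lambda/t}n)$ for metrics of doubling dimension $\lambda$, and
\item $O(r^{1/t}n)$ for weighted $K_r$-minor-free graphs.
\end{itemize}
All constants are absolute. In particular, size $O(n)$ suffices for stretch
$O(\lambda)$ and $O(\log r)$, respectively.
\end{corollary}

\paragraph{Tightness.}
The girth argument of \cite{TZ05} shows that these bounds are optimal up to the
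word size and the constant in the stretch. Let $t\ge1$ and $m\ge2$ be integers,
with $m$ dividing $n$. By the standard deletion method, some graph $H$ on $m$
vertices has girth at least $t+2$ and $\Omega(m^{1+1/t})$ edges.

Give a spanning subgraph $H'$ of $H$ the metric $\min\{d_{H'},t+1\}$. The ends of
an edge of $H$ are at distance $1$ if the edge is in $H'$, and at distance $t+1$
otherwise. An oracle with stretch $t$ therefore determines $H'$. An oracle for a
space containing $n/m$ such metrics needs $\Omega(m^{1/t}n)$ bits.

Viewing the copies as weighted cliques and joining them in a path by bridges
gives a $K_{m+1}$-minor-free graph. Alternatively, put copies $a\ne b$ at
distance $(t+1)4^{\max\{a,b\}}$. Then each ball either lies in one copy or is
covered by two balls of half its radius, so the doubling dimension is at most
$\log m$.

\paragraph{Other metrics.}
Effective resistances in a connected weighted graph are squared Euclidean
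distances \cite{SS08}. So they can be approximated within $1+\eps$ with the size
and query time of Theorem~\ref{thm:euclid}. Theorem~\ref{thm:sketch} gives
stretch $O(D)$ whenever, for each $\Delta$, some random partition into clusters
of diameter at most $\Delta$ separates any $x,y$ with probability at most
$D\,d(x,y)/\Delta$. The sketch is a random two-bit hash of the cluster.

\paragraph{Precise queries in doubling metrics.}
The static oracle of \cite{BGKLR} can also be recovered, without the second term
in its size. Store $d(u,v)$ whenever
$d(u,v)\le C\eps^{-1}2^{\min\{\tp(u),\tp(v)\}}$, for a large constant $C$. Charge
each pair to the endpoint $u$ of smaller $\tp$. Its partners lie in
$N_{\tp(u)}$, so by packing there are $\eps^{-O(\lambda)}$ of them. A query uses
Corollary~\ref{cor} with $t=1$ to find $i$ with $2^i=\Theta(\eps\,d(x,y))$, or
$i=0$ if that would be negative. It then looks up $d(x_i,y_i)$, which by
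(\ref{eq:net}) is within a factor $1\pm O(\eps)$ of $d(x,y)$.

\section{Technical contributions}\label{sec:tech}

\subsection{Reducing the aspect ratio}\label{sec:aspect}

{\bf Proof of Lemma~\ref{lem:aspect}:}
For an integer $j$, a \emph{$j$-component} is a connected component of the graph
that joins points at distance at most $n^{3j}$. It has diameter less than
$n^{3j+1}$, and different $j$-components are more than $n^{3j}$ apart. The sets
that are $j$-components for some $j$ form a tree under inclusion. This tree has
$n$ leaves and no unary nodes, so it has fewer than $2n$ nodes.

Let $C$ be an internal node, and let $j$ be least such that $C$ is a
$j$-component. The children of $C$ are the $(j-1)$-components inside it. Each
$(j-2)$-component inside $C$ is a child or a grandchild of $C$. Let $S_C$ contain
one point from each of these $(j-2)$-components. Its nonzero distances lie in
$(n^{3j-6},n^{3j+1}]$. A node contributes a point only to its parent and its
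grandparent, so $\sum_C|S_C|\le4n$.

Given $x\ne y$, let $C$ be their LCA. Then $d(x,y)>n^{3j-3}$. Level ancestor
queries find the two $(j-2)$-components that contain $x$ and $y$. Their
representatives in $S_C$ are within $n^{3j-5}<d(x,y)/n^2$ of $x$ and $y$,
respectively.\hfill$\Box$

\subsection{Pivots in linear space}\label{sec:pivot}

{\bf Proof of Lemma~\ref{lem:pivot}:}
Fix an order on $S$ in which every $A_k$ is an initial segment. For $u\in N_i$,
let $b(u,i)$ be the first point of $B(u,2^{i+2})$ in this order.

If $R_k(x)=0$, return $x$. Otherwise let $2^i=2R_k(x)$, so that $1\le i\le L$ and
$r_k(x)<2^i$. By (\ref{eq:net}), the ball $B(x_i,2^{i+2})$ meets $A_k$. Hence
$b(x_i,i)\in A_k$, and its distance from $x$ is at most
$2^{i+1}+2^{i+2}=12R_k(x)$.

Each point $u$ stores $b(u,0)$, together with those $b(u,i)$, $1\le i\le\tp(u)$,
that differ from $b(u,i-1)$. It also stores a mask of these indices $i$, so any
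$b(u,i)$ is found in $O(1)$ time. If $z=b(u,i)$ differs from $b(u,i-1)$, then
$2^{i+1}<d(u,z)\le2^{i+2}$. By (\ref{eq:net}), $z_i\ne u$ and
$d(u,z_i)<6\cdot2^i$. Thus $(u,i)$ is $6$-active, and Lemma~\ref{lem:active}
bounds the total size by $O(|S|)$.\hfill$\Box$

\subsection{From good points to all points}\label{sec:peel}

{\bf Proof of Lemma~\ref{lem:peel}:}
Let $Y_0=Z$, and obtain $Y_{j+1}$ by deleting the good points of $Y_j$. Then
$\sum_j|Y_j|\le|Z|/\alpha$. Store the structure of every nonempty $Y_j$. Each
point records the index at which it is good, and its name in each $Y_j$ that
contains it. Given two points, let $j$ be the smaller of their indices. Both
points lie in $Y_j$, and one of them is good there.\hfill$\Box$

\subsection{A window of scales}\label{sec:window}

{\bf Proof of Lemma~\ref{lem:window}:}
Build the hierarchy of Section~\ref{sec:backbone} on $A$. Let $V_i$ be the set of
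$u$ for which $(u,i)$ is $2^{m+2}$-active. By Lemma~\ref{lem:active},
$\sum_i|V_i|=O(m|A|)$.

Fix $i$ and a nonempty $Y\subseteq V_i$. Let $P_0$ be the partition of $Y$ into
singletons. For $1\le j\le m+2$, draw $P_j$ independently from (P) with $h=1$ and
$\rho=2^{i+j}$. Call $u$ good if $B(u,2^{i+j})\cap Y\subseteq P_j(u)$ for all
these $j$. For some outcome, at least $\tau^{-(m+2)}|Y|$ points are good.

For good $u$ and any $v\ne u$ in $Y$, a separation query returns an index $j$
such that
\begin{equation}\label{eq:win}
d(u,v)>2^{i+j},\qquad\mbox{and}\qquad
d(u,v)\le t\,2^{i+j+1}\ \mbox{ if }j<m+2 .
\end{equation}
When $j=0$, the first inequality holds because $u,v\in N_i$. The guarantee
(\ref{eq:win}) is symmetric in $u$ and $v$, so Lemma~\ref{lem:peel} extends it to
all pairs of $V_i$ with size $O(\tau^{m+2}|V_i|)$. A dictionary maps each active
pair $(u,i)$ to the name of $u$ in this structure. The total size is
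$O(m\tau^{m+2}|A|)=O(\tau^{2m+2}|A|)$.

Given $p,q,i$, let $u=p_i$ and $v=q_i$, so that $|d(p,q)-d(u,v)|<2^{i+2}$. There
are three cases.
\begin{itemize}
\item If $u=v$, return $2^{i+2}$.
\item If $u\ne v$, and either one of them is outside $V_i$ or the index $j$
equals $m+2$, then $d(u,v)>2^{i+m+2}$. We may certify that $d(p,q)>2^{i+m}$.
\item Otherwise return $t\,2^{i+j+1}+2^{i+2}$. By (\ref{eq:win}), this is at
least $d(p,q)$ and at most $2t\,d(u,v)+2^{i+2}=O(t(d(p,q)+2^i))$.\hfill$\Box$
\end{itemize}

\end{document}
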